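# Stable solutions of convex semilinear equations have no boundary singularities in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stable solutions of $-\operatorname{div}(A\nabla u)=f(u)$ with zero Dirichlet data, where $f$ is nonnegative, nondecreasing and convex. For $C^1$ domains and continuous coefficients, we prove a universal bound near the boundary in every dimension. We also prove a universal $H^1$ estimate for $f(u)$. Hence, for the Laplacian in a smooth domain, the extremal solution always belongs to $W^{3,2}$, and its singular set is a compact subset of the domain of codimension greater than six. For measurable coefficients and arbitrary bounded domains, extremal solutions are bounded if $n\le6$ and can be unbounded if $n\ge7$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain. Let $L=\operatorname{div}(A\nabla)$, where $A$ is symmetric and measurable on $\mathbb R^n$ and $\Lambda^{-1}I\le A\le\Lambda I$. Write $|X|_A^2=AX\cdot X$ and $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$.

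Throughout, $f\in C^1([0,\infty))$ is **nonnegative, nondecreasing and convex**. A *stable solution* is a nonnegative weak solution $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ of $-Lu=f(u)$ such that
$$Q(\xi):=\int_\Omega|\nabla\xi|_A^2-f'(u)\xi^2\ge0\qquad\text{for all }\xi\in H^1_0(\Omega).$$

Whenever we speak of extremal solutions, we also assume $f(0)>0$ and $f(t)/t\to\infty$. Let $\lambda^*\in(0,\infty)$ be the supremum of the $\lambda$ for which $-Lu=\lambda f(u)$ has a bounded nonnegative solution in $H_0^1(\Omega)$. For $\lambda<\lambda^*$, monotone iteration from $0$ gives the minimal solution $u_\lambda$. It is stable, since $u_{\lambda'}-u_\lambda$ is a positive supersolution of the linearized equation when $\lambda<\lambda'<\lambda^*$. The *extremal solution* is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$. Its *singular set* $\Sigma\subset\overline\Omega$ consists of the points with no neighbourhood on which $u^*$ is bounded. Brezis [2] and Brezis–Vázquez [3] asked how regular $u^*$ is.

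### Previous results

Unless stated otherwise, the following concern $L=\Delta$.

* **Boundedness.** Cabré, Figalli, Ros-Oton and Serra [6] proved a Hölder estimate for $n\le9$ in $C^3$ domains. Interior singularities occur for $n\ge10$. Erneta [10] extended the estimate to $C^{1,1}$ domains and operators with Lipschitz leading coefficients. Huang, Zhou and Zou [14] proved interior estimates for sign-changing $f$.
* **The boundary when $n\ge10$.** To my knowledge, a bound near $\partial\Omega$ for general $f$ was available only in convex domains, by moving planes; see [4].
* **Sobolev regularity.** In every dimension, $\nabla u^*\in L^{2+\gamma}$ [6]. Villegas [18] proved $u^*\in W^{2,n/(n-2)}$ for $n\ge5$. In the ball, Cabré and Capella [5] proved $u^*\in W^{3,2}$.
* **The singular set.** Figalli and Franceschini [11] proved $\mathcal H^{n-2}(\Sigma\cap\Omega)=0$ for general $f$. Under additional asymptotic hypotheses on $f$, they obtained better bounds, including $\dim_{\mathcal H}(\Sigma\cap\Omega)\le n-6$, and sharp bounds for the model nonlinearities.
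* **Measurable coefficients.** The method of Crandall and Rabinowitz [8] reaches $n\le9$ for exponential and power nonlinearities. As noted in [10], it does not cover general $f$. Nedev's argument [16] for general $f$ reaches $n\le3$.

### New results

**Theorem A.** *Let $\Omega$ be of class $C^1$ and let $A$ be continuous. In every dimension there are $\rho,C>0$, depending only on $\Omega$ and $A$, such that every stable solution satisfies*
$$u+f(u)\le C\|u\|_{L^1(\Omega)},\qquad f'(u)\le C\qquad\text{in }\Omega\cap\{d<\rho\}.$$
*In particular, $\operatorname{dist}(\Sigma,\partial\Omega)\ge\rho$ for every extremal solution. If $n\le9$, then also $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$ for some $\alpha=\alpha(\Omega,A)>0$.*

**Theorem B.** *Let $\Omega$ be Lipschitz and let $A$ be measurable. There are $\varepsilon\in(0,1/4)$ and $C$, depending only on $\Omega$ and $\Lambda$, such that every stable solution satisfies*
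$$\|(f(u)-f(0))^p\|_{H^1(\Omega)}\le C\|u\|_{L^1(\Omega)}^p\qquad(1\le p\le1+\varepsilon).$$
*In particular, if $L=\Delta$ and $\Omega$ is $C^3$, then in every dimension*
$$\|u\|_{W^{3,2}(\Omega)}\le C\|u\|_{L^1(\Omega)}.$$
*The extremal solution is integrable and satisfies the same estimates, with nonlinearity $\lambda^*f$. For $n\ge7$, we have $\dim_{\mathcal H}\Sigma\le n-6-4\varepsilon$.*

**Theorem C.** *If $n\le6$, then $u^*$ is bounded for every bounded domain, every measurable $A$ and every $f$. For each $n\ge7$, there are a ball, a uniformly elliptic $A=b(|x|)I$ and a smooth $f$ for which $u^*$ is unbounded.*

Thus the restriction $n\le9$ is a purely interior phenomenon. It is sufficient for continuous coefficients, and must be replaced by $n\le6$ for measurable ones.

We do not prove the bound $\dim_{\mathcal H}\Sigma\le n-10$ for the Laplacian. We also leave open the boundedness of $u^*$ for the Laplacian in Lipschitz domains when $7\le n\le9$, and we do not treat the drift terms allowed in [10].

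There are two main new ingredients. Proposition 2.3 shows that stability *forces* a weak Crandall–Rabinowitz condition on $f$ over the range of $u$. A condition of this kind is a hypothesis in [11]. Theorem 4.1 is a half-space Liouville theorem in all dimensions for possibly singular stable solutions. It rests on a one-dimensional two-point inequality.

**Conventions.** We set $F=f(u)$ and $W=f'(u)$ in $\Omega$. These functions, and all elements of $H_0^1(\Omega)$, are extended by zero. We write $\langle w\rangle_r$ for the mean of $w$ over a ball $B_r$ whose centre is understood, and $Q(\cdot,\cdot)$ for the bilinear form of $Q$. We use freely the linear theory for measurable coefficients [12, Ch. 8], [15], [17].

## 2. Stability forces quantitative convexity

For $s\ge0$, $w=(u-s)_+$ and Lipschitz $\eta$, the equation gives
$$\int|\nabla(w\eta)|_A^2=\int Fw\eta^2+\int w^2|\nabla\eta|_A^2,\qquad -Lw\le F\mathbf 1_{\{u>s\}}\ \text{ in }\mathbb R^n.\tag{2.1}$$

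We also use the standard ground state representation. Let $V$ be bounded on a domain $D$, and suppose $Q_V(\xi):=\int_D|\nabla\xi|_A^2-V\xi^2$ is nonnegative on $H_0^1(D)$. Then $L\phi+V\phi=0$ has a positive solution in $D$, and
$$Q_V(\xi)\ge\int_D\phi^2|\nabla(\xi/\phi)|_A^2\qquad(\xi\in H_0^1(D)).\tag{2.2}$$

**Lemma 2.1 (spectral gap).** *Let either $D=\mathbb R^n$ and $\mu>0$, or $D$ be a bounded Lipschitz domain and $\mu\ge\mu_0(D,\Lambda)$. Suppose $-\mu/100\le V\le\mu$ and $Q_V\ge0$. Then*
$$Q_V(\xi)\ge c_0\mu\int\xi^2,\qquad c_0=c_0(D,\Lambda)>0,$$
*for every $\xi\in H_0^1(D)$ that vanishes a.e. outside $E=\{V\ge\mu/4\}$.*

*Proof.* Rescale so that $\mu=1$. In a ball $B_R\subset D$, test $Q_V\ge0$ with a cutoff equal to $1$ on a concentric ball of volume $\frac9{10}|B_R|$. This gives
$$|E\cap B_R|\le\big(\tfrac1{10}+\tfrac4{100}+CR^{-2}\big)|B_R|.$$
Fix $R=R(n,\Lambda)\ge1$ so that the right side is at most $\frac12|B_R|$.

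In this proof, $d$ denotes the distance to the complement of $D$. Let $\delta\in(0,1)$ and $d(x)>\delta$. If $\mu_0$ is large, the uniform interior cone at $x$ contains a ball $B_{2R}(y)$ centred on its axis, with $|x-y|=CR$. Let $U_x$ be the union of $B_{\delta/2}(x)$, $B_R(y)$ and the $c\delta$-neighbourhood of $[x,y]$. For small $c$, the set $U_x$ has distance at least $c\delta$ from $\partial D$. Its shape is independent of $x$.

By Harnack's inequality, $\sup_{U_x}\phi\le C_\delta\inf_{U_x}\phi$. Since $\xi/\phi$ vanishes on half of $B_R(y)$, Poincaré's inequality gives
$$\int_{B_{\delta/2}(x)}\xi^2\le C_\delta\int_{U_x}\phi^2|\nabla(\xi/\phi)|_A^2.$$
Integrating in $x$ and using (2.2), we get $\int_{\{d>2\delta\}}\xi^2\le C_\delta Q_V(\xi)$. This finishes the case $D=\mathbb R^n$. Otherwise Hardy's inequality, which is scale invariant, gives
$$\int_{\{d\le2\delta\}}\xi^2\le C\delta^2\int|\nabla\xi|_A^2\le C\delta^2\Big(Q_V(\xi)+\int\xi^2\Big).$$
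Choose $\delta$ small and add the two estimates. ∎

**Lemma 2.2.** *Let $u$ be a stable solution in any bounded domain, let $0\le s<M=\sup u$, and let $\mu>0$ satisfy $f'(M)\le\mu$. Suppose $Q(\xi)\ge c\mu\int\xi^2$, with $c>0$, for all $\xi\in H_0^1(\Omega)$ vanishing outside $\{u>s\}$. Then $f(M)\le C(n,\Lambda,c)f(s)$.*

*Proof.* Rescale so that $\mu=1$, and put $w=(u-s)_+$. Convexity gives $F\le f(s)+Ww$. By (2.1),
$$c\int w^2\eta^2\le Q(w\eta)\le f(s)\int w\eta^2+\int w^2|\nabla\eta|_A^2.$$
Take $\eta=e^{-\beta|x-x_0|}$ with $\Lambda\beta^2=c/2$. Then $\|w\eta\|_{L^2}\le Cf(s)$ for every $x_0$. Since $-Lw\le w+f(s)$ in $\mathbb R^n$, local boundedness of subsolutions gives $\sup w\le Cf(s)$. Finally, $f(M)\le f(s)+\sup w$. ∎

**Proposition 2.3.** *Let $\Omega$ be Lipschitz. There are $\mu_0$ and $K\ge2$, depending only on $\Omega$ and $\Lambda$, with the following property. If $u$ is a stable solution, $0<t\le\sup u$ and $f'(t)\ge\mu_0$, then*
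$$0\le s<t,\quad f'(s)\ge\tfrac12f'(t)\quad\Longrightarrow\quad f(t)<Kf(s).\tag{S}$$

*Proof.* If $f(0)=0$, then $Q(u)=\int u(F-uW)$ has a nonpositive integrand. Hence $f$ is linear on $[0,\sup u]$, with slope at most the first eigenvalue of $-L$. Taking $\mu_0$ larger than this eigenvalue excludes this case. So assume $f(0)>0$.

Let $h$ equal $f$ on $[0,t]$ and continue along the tangent line beyond $t$. Since $h\le f$, monotone iteration gives a solution $0\le v\le u$ of $-Lv=h(v)$ in $H_0^1(\Omega)$. It is stable because $h'(v)\le f'(u)$.

We claim that $\sup v\ge t$. Otherwise $-Lv=f(v)$, and $w=u-v>0$ by the strong maximum principle. By convexity,
$$0\le Q(w)=\int\big(f(u)-f(v)-f'(u)w\big)w\le0.$$
Thus $f'$ is constant on each interval $[v(x),u(x)]$. It follows that $W$ is locally constant, hence constant. Since $\inf u=0$, we get $F=f(0)+Wu$, so $Q(w,u)=f(0)\int w>0$. This is impossible because $Q\ge0$ and $Q(w)=0$.

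Apply Lemma 2.1 with $V=h'(v)$ and $\mu=f'(t)$, noting that $\{v>s\}\subset E$. Lemma 2.2, applied to $v$, gives $f(t)\le h(\sup v)\le Cf(s)$. ∎

## 3. Universal estimates and the proof of Theorem B

In this section $\Omega$ is Lipschitz, $u\not\equiv0$ is a stable solution, and constants depend only on $\Omega$ and $\Lambda$. Put
$$a=f(0),\qquad g=f-a,\qquad\Phi=g^p,\qquad G(t)=\int_0^t(\Phi')^2.$$

**Lemma 3.1.** *There are $\kappa,\varepsilon\in(0,1/4)$ such that, for $1\le p\le1+\varepsilon$ and $0\le s\le t\le\sup u$,*
$$f(t)\le(1-\kappa)f'(t)(t-s)+Cf(s)+C(t-s),\tag{3.1}$$
$$fG\le(1-\kappa)f'\Phi^2+C\Phi^2+Ca^{2p}(1+f')\quad\text{at }t.\tag{3.2}$$

*Proof.* Let $\kappa=\frac16(2K)^{-3}$. Inequality (3.1) is immediate if $f'(t)<\mu_0$ or $f(t)\le4Kf(s)$. Otherwise choose $\sigma\in(s,t)$ with $f(\sigma)=f(t)/K$. By (S), $f'(\sigma)<f'(t)/2$. Therefore
$$f'(t)(t-s)\ge f(t)-f(\sigma)+2\big(f(\sigma)-f(s)\big)\ge\big(1+\tfrac1{2K}\big)f(t),$$
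which proves (3.1).

Next,
$$G(t)=\frac{p^2}{2p-1}\int_0^tf'\,(g^{2p-1})'\le2f'(t)g(t)^{2p-1}.$$
This gives (3.2) if $f'(t)<\mu_0$ or $g(t)\le a/\kappa$. Otherwise choose again $\sigma$ with $f(\sigma)=f(t)/K$. Then $g(\sigma)\ge g(t)/(2K)$ and $f'\le f'(t)/2$ on $[0,\sigma]$. The last integral is therefore at most $(1-3\kappa)f'(t)g(t)^{2p-1}$. Since $f(t)\le(1+\kappa)g(t)$, for small $\varepsilon=\varepsilon(K)$ we obtain
$$fG\le(1-\kappa)f'\Phi^2\quad\text{at }t.\tag{3.3}$$
This proves (3.2). ∎

We recall two standard facts.

**(I)** Suppose $0\le w\in H^1(B_{2r})$, $b\ge0$, and
$$\int|\nabla(w\eta)|^2\le C\int w^2\big(|\nabla\eta|^2+r^{-2}\eta^2\big)+Cr^{n-2}b^2$$
for all cutoffs $0\le\eta\le1$ supported in $B_{2r}$. Then, for $0<q\le1$,
$$\langle w^2+r^2|\nabla w|^2\rangle_{3r/2}\le C_q\big(\langle w^q\rangle_{2r}^{1/q}+b\big)^2.$$
This follows from Sobolev's inequality, interpolation and the iteration lemma [13, Lemma 6.1].

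**(II)** If $v\in H_0^1(B_r)$ solves $-Lv=F\ge0$, the Green function bounds [15] give
$$cr^2\langle F\rangle_{r/2}\le\langle v\rangle_r\le Cr^2\langle F\rangle_r.$$
If $B_r\subset\Omega$, then $v\le u-\inf_{B_r}u$, and hence
$$r^2\langle F\rangle_{r/2}\le C\big\langle u-\inf_{B_r}u\big\rangle_r.\tag{3.4}$$

**Lemma 3.2.** *For $s\ge0$, $w=(u-s)_+$ and every ball $B_r\subset\mathbb R^n$ with $r\le1$,*
$$\langle w^2+r^2|\nabla w|^2+r^2Ww^2\rangle_r\le C\big(\langle w\rangle_{2r}+r^2f(s)\big)^2.\tag{3.5}$$
*Moreover, with $\tau_0=\|u\|_{L^1}/(4|\Omega|)$,*
$$f(2\tau_0)\le C\tau_0,\qquad f'(2\tau_0)\le C.\tag{3.6}$$

*Proof.* By (2.1), (3.1) and stability,
$$\kappa\int|\nabla(w\eta)|_A^2\le C\int w^2(|\nabla\eta|^2+\eta^2)+Cf(s)\int w\eta^2.$$
Fact (I), with $b=r^2f(s)$, bounds the first two terms in (3.5). Stability then bounds the third.

By (3.4), $a\le C\|u\|_{L^1}$. Thus (3.5) with $s=0$ and a covering give $\|u\|_{H^1}\le C\tau_0$. By Cauchy–Schwarz, $|\{u>2\tau_0\}|\ge c$. Now (3.6) follows from
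$$\int Wu^2\le\int|\nabla u|_A^2=\int Fu\le C\tau_0^2.\qquad∎$$

Define the mean oscillation $\omega(z,r)=\min_{s\in\mathbb R}|B_r|^{-1}\int_{B_r(z)}|u-s|$. The minimum is attained at any median of $u$ in $B_r(z)$.

**Lemma 3.3.** *Consider balls centred at $z\in\overline\Omega$, and let $r\le r_0(\Omega)$. Set $m=\langle u\rangle_{8r}$. If $B_{8r}\subset\Omega$, we may instead set $m=\omega(z,8r)$. In either case,*
$$r^2a\le Cm,\qquad r^2\langle|\nabla u|^2\rangle_{4r}\le Cm^2,$$
$$\langle\Phi(u)^2+r^2|\nabla\Phi(u)|^2\rangle_r\le C(m/r^2)^{2p}.$$

*Proof.* In the first case let $s=0$. In the second let $s$ be a median of $u$ in $B_r$. In both cases $\langle|u-s|\rangle_{8r}\le Cm$.

We first show that $r^2f(s)\le Cm$. In the first case, apply (3.4) in a ball of radius $cr$ contained in $\Omega\cap B_r$. In the second, $(s-u)_+$ is a subsolution, so $u\ge s-Cm$ in $B_{6r}$. Apply (3.4) in $B_{2r}$, using that $F\ge f(s)$ on half of $B_r$.

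The bound on $\nabla u$ now follows from (3.5), together with Caccioppoli's inequality for $(s-u)_+$ in the second case.

Next we claim that
$$a^2\int_{B_{2r}}(1+W)\le Cr^{n-6}m^2.\tag{3.7}$$
In the second case, stability gives $\int_{B_{2r}}W\le Cr^{n-2}$, which suffices. In the first, (3.6) gives $a^2W\le Ca^2+CWu^2$, and we use (3.5).

Let $\eta$ be a cutoff in $B_{2r}$. Test the equation with $G(u)\eta^2$ and stability with $\Phi(u)\eta$. Since $\Phi$ is convex, $G\le\Phi\Phi'$. Using (3.2), we find
$$\begin{aligned}\kappa\int|\nabla\Phi(u)|_A^2\eta^2\le{}&4\int\Phi(u)\eta\,|\nabla\Phi(u)|_A|\nabla\eta|_A\\&+C\int\Phi(u)^2(|\nabla\eta|^2+\eta^2)+Ca^{2p}\int(1+W)\eta^2.\end{aligned}$$
By Young's inequality and (3.7), fact (I) applies to $\Phi(u)$ with $b=(m/r^2)^p$. We take $q=1/(3p)$, so it remains to estimate $\langle F^{1/3}\rangle_{2r}$.

Put $d_r=\min(d,r)$. Testing the equation with $d_r$ times a cutoff gives
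$$\int_{B_{2r}}Fd_r\le C\int_{B_{4r}}|\nabla u|\le Cr^{n-1}m.$$
Since $\Omega$ is Lipschitz, $\int_{\Omega\cap B_{2r}}d_r^{-1/2}\le Cr^{n-1/2}$. Hölder's inequality yields $\langle F^{1/3}\rangle_{2r}\le C(m/r^2)^{1/3}$. ∎

The next criterion holds up to the boundary. A different interior criterion, in terms of $W$, is proved in [11].

**Lemma 3.4.** *There is $\varepsilon_0>0$ with the following property. If $s\ge0$, $\tau>0$, $r\le1$ and*
$$\langle(u-s)_+\rangle_{2r}+r^2f(s+2\tau)\le\varepsilon_0\tau,$$
*then $u\le s+\tau$ a.e. in $B_r$.*

*Proof.* Fix a Lebesgue point $x\in B_r$ and use balls centred at $x$. Define
$$r_j=4^{-j}r,\qquad s_0=s,\qquad e_j=\langle(u-s_j)_+\rangle_{r_j},\qquad s_{j+1}=s_j+C_1e_j.$$
Let $v\in H_0^1(B_{r_j/2})$ solve $-Lv=F$. By (2.1), $(u-s_j)_+-v$ is a subsolution. For a suitable $C_1$, it is therefore at most $C_1e_j$ in $B_{r_{j+1}}$. Hence $(u-s_{j+1})_+\le v$ there, and (II) gives
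$$e_{j+1}\le Cr_j^2\langle F\rangle_{r_j/2}.\tag{3.8}$$

Put $b=f(s+2\tau)$ and $y_j=(e_j+r_j^2b)/\tau$. As long as $s_j\le s+\tau$, convexity gives $F\le b+W(u-s_j)_+^2/\tau$. Thus (3.5) and (3.8) imply
$$y_{j+1}\le C(16^{-j}\varepsilon_0+y_j^2),\qquad y_0\le2^n\varepsilon_0.$$
For small $\varepsilon_0$, induction gives $y_j\le2^{-j}\sqrt{\varepsilon_0}$ and $s_j\le s+\tau$ for all $j$. Hence $u(x)\le s+\tau$. ∎

**Proof of Theorem B.** The $H^1$ estimate follows from Lemma 3.3 by covering. For $L=\Delta$, the $W^{3,2}$ estimate follows from the case $p=1$ and elliptic regularity.

By (3.6), $\lambda f'(c\|u_\lambda\|_{L^1})\le C$. Since $f'\to\infty$, the $u_\lambda$ are bounded in $L^1$. So the estimates pass to $u^*$, which is a weak solution in $H^1_0(\Omega)$ with right side $F=\lambda^*f(u^*)\in L^2$.

Let $n\ge7$, $p=1+\varepsilon$ and $0<\gamma<2p$. Since $\Phi(u^*)\in H^1(\mathbb R^n)$, the standard density theorem shows that, for $x$ outside an $\mathcal H^{n-2-2\gamma}$-null set,
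$$\int_{B_r(x)}|\nabla\Phi(u^*)|^2\le C_xr^{n-2-2\gamma}\qquad(r\le1).$$
Fix such an $x$. Poincaré's inequality on dyadic balls gives $\langle\Phi(u^*)\rangle_r\le C_xr^{-\gamma}$, and hence $r^2\langle F\rangle_r\le C_xr^{2-\gamma/p}$.

Inequality (3.8) uses only the equation, so it holds for $u^*$. It shows that $\sum e_j<\infty$. Thus $s_j\uparrow s_\infty<\infty$ and $\langle(u^*-s_\infty)_+\rangle_{r_j}\to0$. Lemma 3.4, with $s=s_\infty$ and $\tau=1$, bounds all the $u_\lambda$ uniformly near $x$. Hence $x\notin\Sigma$. Letting $\gamma\uparrow2p$ proves the dimension bound. ∎

## 4. A Liouville theorem in every dimension

Blow-up limits may be singular, and their nonlinearities may be nonsmooth or take the value $+\infty$. The following notion records the properties we need.

A *stable triple* in an open set $U$ consists of $u\in H^1_{\rm loc}(U)$, $0\le F\in L^2_{\rm loc}(U)$ and a measurable $W\ge0$ such that:

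* $-\Delta u=F$;
* $Q(\xi):=\int|\nabla\xi|^2-W\xi^2\ge0$ for all $\xi\in H_0^1(U)$;
* for all $x,y$ in a set $Z\subset U$ of full measure,
$$F(y)\ge F(x)+W(x)\big(u(y)-u(x)\big).\tag{T}$$

Write $\mathbb R^n_+=\{x_n>0\}$ and $B_R^+=B_R(0)\cap\mathbb R^n_+$.

**Theorem 4.1.** *Let $(u,F,W)$ be a stable triple in $\mathbb R^n_+$ with $u\ge0$. Suppose that $u$ and $F$ belong to $H^1(B_R^+)$ for every $R$, with norms growing at most polynomially in $R$, and that both have zero trace on $\{x_n=0\}$. Then $u=cx_n$ for some $c\ge0$.*

The strategy of proving convexity in $x_n$ is due to Chen, Lin and Zou [7]. Dupaigne, Sirakov and Souplet [9] extended it to unbounded monotone classical solutions. Here we must first prove monotonicity, without any local bound on $u$ or $W$. The next lemma makes this possible because its constant is independent of $b$.

**Lemma 4.2.** *Let $u\in H^1(0,T)$, let $b:(0,T)\to\mathbb R$ be Borel, and put $D=\max_{0\le s\le t\le T}(u(s)-u(t))$. Then, with an absolute constant $c>0$,*
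$$\iint_{\{s<t,\ u(s)>u(t)\}}\big|u'(s)+u'(t)-b(s)(u(s)-u(t))\big|^2\,ds\,dt\ge cD^2.$$

*Proof.* By homogeneity, assume $D=100=u(s_0)-u(t_0)$ with $s_0<t_0$. For $0<h<100$, let $\sigma(h)$ be the first time after $s_0$ at which $u=u(s_0)-h$. Then $\sigma$ is increasing. By the area formula, $P(h)=-u'(\sigma(h))$ exists and is positive for a.e. $h$, and
$$\int_0^T\psi\ge\int_0^{100}\psi(\sigma(h))\frac{dh}{P(h)}\qquad\text{for Borel }\psi\ge0.$$
For $h<k$, set
$$q(h,k)=\frac{P(h)+P(k)}{k-h},\qquad e(h,k)=1+\frac{b(\sigma(h))}{q(h,k)}.$$
At $(\sigma(h),\sigma(k))$, the integrand in the lemma equals $(P(h)+P(k))^2e^2\ge4P(h)P(k)e^2$. Hence the integral is at least $4\iint_{h<k}e^2$.

Choose $h_0,\dots,h_4$ in the unit intervals with left endpoints $0,1,49,50,99$, such that all $P_i=P(h_i)$ are positive. Suppose $|e(h_i,h_j)|\le1/3$ for all $i<j$. Then $q(h_i,h_j)\le2q(h_i,h_l)$ whenever $j,l>i$. The choices $(i,j,l)=(0,1,3)$, $(0,4,3)$ and $(2,3,4)$ give
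$$P_0+P_3\ge12(P_0+P_1),\qquad P_0+P_4\le5(P_0+P_3),\qquad P_2+P_4\ge12(P_2+P_3).$$
The first two imply $P_4\le10P_3$, while the third implies $P_4\ge12P_3$. This contradiction shows that $\sum_{i<j}e(h_i,h_j)^2\ge1/9$. Integrating over the five intervals gives $\iint_{h<k}e^2\ge1/9$. ∎

**Proof of Theorem 4.1.** We write $u_n=\partial u/\partial x_n$.

*Step 1: $u_n\ge0$.* For $\theta>0$, define
$$w_\theta(x',s)=\big(u(x',s)-u(x',\theta-s)\big)_+\quad\text{for }0<s<\theta/2,$$
and set $w_\theta=0$ elsewhere. Since $u\ge0$ and $u(x',0)=0$, this function has zero trace on both sides of the slab. Let $\eta\in C_c^\infty(\mathbb R^{n-1})$. Test the difference of the equations for $u$ and its reflection with $w_\theta\eta^2$. By (T),
$$Q(w_\theta\eta)\le\int w_\theta^2|\nabla\eta|^2.\tag{4.1}$$

Let $Q_j\ge Q$ be the form with potential $\min(W,j)$. Let $\phi_j$ be the corresponding positive solution in (2.2), and put $b_j=\partial_n\log\phi_j$. Then
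$$Q_j(w_\theta\eta)\ge\int\eta^2|\partial_nw_\theta-b_jw_\theta|^2.$$
On $\{w_\theta>0\}$, we have $\partial_nw_\theta=u_n(x',s)+u_n(x',\theta-s)$. Put
$$D_T(x')=\max_{0\le s\le t\le T}\big(u(x',s)-u(x',t)\big).$$
Integrate over $0<\theta<2T$, substitute $t=\theta-s$, and apply Lemma 4.2 for a.e. $x'$. This gives
$$\int_0^{2T}Q_j(w_\theta\eta)\,d\theta\ge c\int D_T^2\eta^2\,dx'.$$
Let $j\to\infty$, using dominated convergence, and apply (4.1):
$$\int D_T^2\eta^2\,dx'\le CT^2\int D_{2T}^2|\nabla\eta|^2\,dx'.$$
Iterate this $k$ times. Since $D_T^2\le T\int_0^Tu_n^2\,ds$, for large $R$ we obtain
$$\int_{|x'|<R}D_T^2\le C_{k,T}R^{-2k}\int_{|x'|<2^kR}D_{2^kT}^2\le C_{k,T}R^{N-2k},$$
where $N$ is independent of $k$. Choosing $2k>N$ and letting $R\to\infty$ gives $D_T=0$ for every $T$.

*Step 2: $u_{nn}\ge0$.* By boundary regularity, $u\in H^3(B_R^+)$, with polynomially growing norms. The trace of $u_{nn}=-F-\Delta_{x'}u$ on $\{x_n=0\}$ is zero.

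Let $0\le\xi\in C_c^\infty(\mathbb R^n_+)$. By stability, $v\mapsto Q(v,\xi)$ is continuous on $H^1_{\rm loc}$. For small $|h|$, (T) gives
$$Q\big(u(\cdot+he_n)-u,\xi\big)\ge0.$$
Dividing by $|h|$ and letting $h\to0$ from both sides gives $Q(u_n,\xi)=0$. Adding the inequalities for $h$ and $-h$ and dividing by $h^2$ gives $Q(u_{nn},\xi)\ge0$. Also,
$$Q(x_nu_n,\xi)=Q(u_n,x_n\xi)-2\int u_{nn}\xi=-2\int u_{nn}\xi.$$
For $\delta>0$, put $\psi=-u_{nn}-\delta x_nu_n$. Since $u_n\ge0$,
$$Q(\psi,\xi)\le2\delta\int u_{nn}\xi\le-2\delta\int\psi\xi.$$
The function $\psi$ has zero trace. By density, we may therefore take $\xi=\psi_+\eta^2$ with $\eta\in C_c^\infty(\mathbb R^n)$. Since $Q(\psi,\psi_+\eta^2)=Q(\psi_+\eta)-\int\psi_+^2|\nabla\eta|^2$, stability gives
$$2\delta\int\psi_+^2\eta^2\le\int\psi_+^2|\nabla\eta|^2.$$
Iteration and polynomial growth force $\psi_+=0$. Now let $\delta\downarrow0$.

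*Step 3: conclusion.* Assume $u\not\equiv0$. As $u$ is superharmonic, it has a positive lower bound on each set $\{|x'|<R,\ 1<x_n<2\}$. Convexity in $x_n$ and the boundary condition give $u\ge c_Rx_n$ on $\{|x'|<R,\ x_n>2\}$, with $c_R>0$. Thus every superlevel set of $u$ contains arbitrarily large balls, up to null sets.

Fix $x_0\in Z$. By (T), $W\ge W(x_0)$ a.e. on $\{u>u(x_0)\}$. Stability on large balls forces $W(x_0)=0$. Hence $W=0$, and (T) shows that $F$ is constant. Its trace is zero, so $F=0$. Finally, a nonnegative harmonic function in $\mathbb R^n_+$ that vanishes on the boundary is a multiple of $x_n$. ∎

## 5. Proof of Theorem A

The case $u\equiv0$ is trivial. Dividing $u$ by a constant and changing $f$ accordingly, we normalize $\|u\|_{L^1}=1$.

### The boundary estimate

We claim that
$$\langle u\rangle_r\le Cr^{1/2}\quad\text{for all balls centred on }\partial\Omega.\tag{5.1}$$
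Let $\Theta_k<\infty$ be the supremum of $r^{-1/2}\langle u\rangle_r$ over all $f$, all normalized stable solutions, all boundary centres and all $r\ge1/k$. Suppose $\Theta_k\to\infty$. Choose $f_k,u_k,z_k$ and $r_k\ge1/k$ attaining at least $\Theta_k/2$. Then $r_k\to0$.

Let $m_k$ be the mean of $u_k$ on $B_{r_k}(z_k)$. With $u_k$ evaluated at $z_k+r_kx$, set
$$v_k=\frac{u_k}{m_k},\qquad F_k=\frac{r_k^2\big(f_k(u_k)-f_k(0)\big)}{m_k},\qquad a_k=\frac{r_k^2f_k(0)}{m_k},\qquad W_k=r_k^2f_k'(u_k).$$
By construction,
$$\langle v_k\rangle_1=1,\qquad\langle v_k\rangle_R\le2R^{1/2}\quad(R\ge1).\tag{5.2}$$
Apply Lemma 3.3 with $p=1$ at radius $Rr_k$. For each $R\ge1$ and all large $k$, it gives
$$\|v_k\|_{H^1(B_R)}+\|F_k\|_{H^1(B_R)}\le CR^{N},\qquad a_k\le CR^{-3/2},$$
with $N=N(n)$. Hence $a_k\to0$. Along a subsequence, $v_k\to v$ and $F_k\to F$ weakly in $H^1_{\rm loc}(\mathbb R^n)$, strongly in $L^2_{\rm loc}$, and a.e.

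Since $\Omega$ is $C^1$ and $A$ is continuous, we may assume that the rescaled domains converge to a half-space and that the rescaled coefficients converge locally uniformly to a constant matrix. Both $v$ and $F$ vanish outside this half-space, so their traces are zero.

Put $W=\liminf W_k$. The equation passes to the limit. Stability passes to the limit by Fatou's lemma, and in particular $W<\infty$ a.e. The tangent inequality for $f_k$ gives (T).

After a linear change of variables, Theorem 4.1 shows that $v$ is linear in the half-space. This contradicts (5.2) and proves (5.1).

By (5.1) and (3.6), Lemma 3.4 applies at every boundary point with $s=0$, $\tau=\tau_0$ and a fixed small radius $\rho$. Thus $u\le\tau_0$ in $\{d<\rho\}$, and (3.6) bounds $f(u)$ and $f'(u)$ there. The assertion about $\Sigma$ follows because the $u_\lambda$ are bounded in $L^1$.

### The Hölder estimate for $n\le9$

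We use the following theorem [6, Theorem 1.2]. If $n\le9$ and $v\in C^2(B_1)$ is a stable solution of $-\Delta v=h(v)$, with $0\le h\in C^1(\mathbb R)$, then
$$\|v\|_{C^{\alpha_0}(\overline B_{1/2})}\le C\|v\|_{L^1(B_1)},\tag{5.3}$$
where $\alpha_0>0$ and $C$ are dimensional.

We first extend (5.3) to stable triples $(v,F,W)$ in $\mathbb R^n$, by an approximation as in [6, §4]. Set
$$h(t)=\sup_{x\in Z}\big(F(x)+W(x)(t-v(x))\big)_+.$$
This is a convex, nondecreasing, lower semicontinuous function with values in $[0,\infty]$. By (T), $h(v)=F$, and $W(x)$ is a subgradient of $h$ at $v(x)$. Truncating the slope and mollifying from the left gives smooth, Lipschitz, nonnegative, nondecreasing, convex functions $h_j\uparrow h$ with $h_j'(v)\le W$.

Monotone iteration from the harmonic extension of $v|_{\partial B_1}$ gives minimal solutions $v_j\le v$ of $-\Delta v_j=h_j(v_j)$ in $B_1$, with the same boundary values as $v$. They are smooth in $B_1$ and stable. They increase to a solution $\bar v$ of $-\Delta\bar v=h(\bar v)$.

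By convexity, $w=v-\bar v\in H_0^1(B_1)$ satisfies $Q(w)\le0$. Its zero extension therefore minimizes $Q$ on $H^1(\mathbb R^n)$, so $-\Delta w=Ww\ge0$ in $\mathbb R^n$. As $w\ge0$ has compact support, $w=0$. Hence (5.3) passes to $v$.

Now return to $u$. The boundary estimate and linear theory give a uniform $C^{\alpha_1}$ bound in $\{d<\rho/2\}$ for some $\alpha_1>0$. Fix $0<\alpha<\min(\alpha_0,\alpha_1)$. By Campanato's characterization, it suffices to prove $\omega(z,r)\le Cr^\alpha$ for all $z$ and $r$.

If this fails, repeat the selection above with $r^{-\alpha}\omega(z,r)$ and arbitrary centres. Then $r_k\to0$, and $d(z_k)\ge\rho/4$ for large $k$. Subtract a median of $u_k$ on $B_{r_k}(z_k)$, and normalize by $m_k=\omega(z_k,r_k)$.

The second case of Lemma 3.3 gives the same compactness, now with $F=\lim(F_k+a_k)$. After a linear change of variables, the limit is a stable triple in $\mathbb R^n$. The function $v$ is nonconstant and has mean oscillation at most $CR^\alpha$ on $B_R$ for $R\ge1$. Rescaling (5.3) and subtracting a constant gives
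$$[v]_{C^{\alpha_0}(B_{R/2})}\le CR^{\alpha-\alpha_0}\to0\qquad(R\to\infty),$$
a contradiction. ∎

## 6. Proof of Theorem C

### Boundedness for $n\le6$

Let $\Omega$ be any bounded domain, and suppose $u^*$ is unbounded. The iterates defining $u_\lambda$ are nonnegative, nondecreasing and convex in $\lambda$. So $\lambda\mapsto\sup u_\lambda$ is convex and continuous on $[0,\lambda^*)$. Consequently every $t>0$ equals $\sup u_\lambda$ for some $\lambda$.

For large $t$, put $\ell(t)=f(t)/f'(t)$. As before, $a=f(0)$ and $g=f-a$. Constants $C$ may now depend on $f$, but not on $t$ or $\lambda$.

*Step 1: there are $\delta>0$ and $K\ge2$ such that (S) holds whenever $\ell(t)\le\delta t$.*

Choose $u=u_\lambda$ with $\sup u=t$. Put $\mu=\lambda f'(t)$, $W=\lambda f'(u)$ and
$$V=\lambda t^{-2}u\big(uf'(u)-f(u)\big),$$
extended by zero. For $\zeta\in C_c^\infty(\mathbb R^n)$, (2.1) gives
$$0\le Q(u\zeta)=\int u^2|\nabla\zeta|_A^2-t^2\int V\zeta^2.$$
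Thus $Q_V\ge0$ on all of $\mathbb R^n$, and $-\delta\mu\le V\le\mu$.

If $s<t$ and $f'(s)\ge f'(t)/2$, then $t-s\le2\ell(t)\le2\delta t$. Hence, on $\{u>s\}$,
$$W\ge\mu/2,\qquad V\ge(1-2\delta)^2W-\delta\mu\ge W-5\delta\mu.$$
Take $\delta=\min(1/100,c_0/10)$, with $c_0$ from Lemma 2.1 for $D=\mathbb R^n$. For $\xi\in H_0^1(\Omega)$ vanishing outside $\{u>s\}$, that lemma gives
$$Q(\xi)\ge Q_V(\xi)-5\delta\mu\int\xi^2\ge\tfrac12c_0\mu\int\xi^2.$$
Lemma 2.2 now gives (S).

*Step 2: an integral bound and its pointwise consequence.*

Following Nedev [16], put
$$H(t)=g(t)f'(t)-\int_0^t(f')^2=\int_0^tg\,df'.$$
This function is nondecreasing, and
$$H(t)\ge g(s)\big(f'(t)-f'(s)\big)\qquad(s\le t).\tag{6.1}$$
In particular, $H/f'\to\infty$. Test stability with $g(u_\lambda)$ and the equation with $\int_0^{u_\lambda}(f')^2$. This gives $\int(fH)(u_\lambda)\le a\int(gf')(u_\lambda)$, and therefore $\int(fH)(u_\lambda)\le C$.

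For large $t$, choose $\tau<t$ with $f(\tau)=f(t)/2$, and choose $\lambda$ with $\sup u_\lambda=t$. Convexity and the $L^\infty$ estimate [17] on $\{u_\lambda>\tau\}$ give
$$\frac{f(t)}{2f'(t)}\le t-\tau\le Cf(t)\,|\{u_\lambda>\tau\}|^{2/n}.$$
Combining this with the integral bound, and using $n\le6$, we obtain
$$f(\tau)H(\tau)\le Cf'(t)^{n/2}\le Cf'(t)^3.\tag{6.2}$$

*Step 3: $\ell(t)\le\delta t$ for all large $t$.*

Suppose $t$ is large and $\ell(t)>\delta t$. With $\tau$ as above,
$$f(\tau)\ge\tfrac12\delta tf'(t),\qquad f'(\tau)\ge g(\tau)/\tau\ge\tfrac14\delta f'(t).$$
So (6.2) gives $H(\tau)\le Cf'(\tau)^2/t$.

Choose $\sigma<\tau$ with $f'(\sigma)=f'(\tau)/2$, and note that $\sigma\to\infty$ as $t\to\infty$. By (6.1), $\ell(\sigma)\le C/t$. On the other hand, $\ell(\tau)\ge\ell(t)/2>1$. Hence some $t_1\in(\sigma,\tau)$ satisfies $\ell(t_1)=1\le\delta t_1$.

Since $f'(\sigma)\ge f'(t_1)/2$, Step 1 gives $f(t_1)<Kf(\sigma)$. Therefore $1\le K\ell(\sigma)\le C/t$, which is false for large $t$.

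*Step 4: conclusion.*

We now have (S) for all large $t$. The proof of (3.3) shows that, for some $p>1$,
$$fG\le(1-\kappa)f'\Phi^2+C\qquad\text{on }[0,\infty).$$
Testing the equation with $G(u_\lambda)$ and stability with $\Phi(u_\lambda)$ gives $\int|\nabla\Phi(u_\lambda)|^2\le C$. Since $H_0^1(\Omega)\subset L^3(\Omega)$ for $n\le6$, the functions $f(u_\lambda)$ are bounded in $L^{3p}$. As $3p>n/2$, the $u_\lambda$ are uniformly bounded, a contradiction.

### The example for $n\ge7$

Let $N=16$. Let $f_0$ and $\phi_0$ be the piecewise linear functions on $\mathbb R$ with $f_0(j)=N^j$ and $\phi_0(j)=(2N)^j$ for $j\in\mathbb Z$. Obtain $f$ by convolving $f_0$ with a mollifier supported in $(0,\delta)$. Obtain $\phi$ by convolving $\phi_0$ with a mollifier supported in $(-\delta,0)$. Both functions are smooth, positive, increasing and convex, and
$$f(t+1)=Nf(t),\qquad\phi(t+1)=2N\phi(t).$$

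Put $J=f\phi'-f'\phi$. On $[-\delta,0]$, the derivative $\phi'$ increases from $1-\frac1{2N}$ to $2N-1$, and
$$f=1+O(\delta),\qquad J=\phi'-1+\tfrac1N+O(\delta).$$
On $[0,1-\delta]$, we have $\phi''=0$ and
$$J\ge(2N-1)f_0-(N-1)\phi_0-O(\delta)=N-O(\delta).$$
Thus $J>0$ for small $\delta$, and $k_0=f\phi''/J$ is nonnegative and $1$-periodic. As $\delta\to0$,
$$\int_0^1k_0\longrightarrow\int_{1-1/(2N)}^{2N-1}\frac{dz}{z-1+1/N}<\log(4N^2)=\tfrac52\log N.$$
Since $n\ge7$, we can fix a small $\delta$ and a constant $c>0$ such that $k=k_0+c$ satisfies
$$\int_0^1k=\big(\tfrac n2-1\big)\log N.$$

For $t\ge0$, define
$$m(t)=\exp\Big(-\int_0^tk\Big),\qquad r(t)^n=n\int_t^\infty\frac{km}{f}.$$
Then $m(t+1)=N^{1-n/2}m(t)$ and $r(t+1)=N^{-1/2}r(t)$. On $\Omega=B_{r(0)}$, set
$$u(x)=t,\qquad b(|x|)=\frac{k(t)m(t)^2}{f(t)r(t)^{2n-2}}\qquad\text{when }|x|=r(t).$$
The expression for $b$ is positive, smooth and $1$-periodic in $t$. Hence $A=bI$, extended by $I$ outside $\Omega$, is uniformly elliptic. Direct differentiation gives, away from the origin,
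$$br^{n-1}|\nabla u|=m(u),\qquad-Lu=f(u),\qquad|\nabla u|_A^2=\frac{f(u)}{k(u)}.$$
The energy of $u$ is a constant multiple of $\int_0^\infty m<\infty$. Moreover,
$$L\phi(u)+f'(u)\phi(u)=\Big(\frac{f\phi''}{k}-J\Big)(u)\le0,$$
so $\phi(u)$ is a positive supersolution of the linearized equation away from the origin. Since the origin has zero capacity, $u$ is an unbounded weak solution in $H_0^1(\Omega)$, and $Q\ge0$ on $H_0^1(\Omega)$.

We finish with the arguments of [1] and [3]. If $v$ were a bounded nonnegative solution for some $\lambda\ge1$, then $w=(u-v)_+$ would satisfy
$$Q(w)\le\int\big(f(u)-f(v)-f'(u)w\big)w<0.$$
The last inequality is strict because $f$ is not affine on $[v(x),u(x)]$ for $x$ near the origin. So no such $v$ exists.

For $0<\lambda<1$, put $h(t)=\int_0^t1/f$ and $\Psi=h^{-1}(\lambda h)$. The function $\Psi$ is bounded and concave, and $\Psi'=\lambda f(\Psi)/f$. Hence $\Psi(u)$ is a bounded supersolution for the parameter $\lambda$.

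It follows that $\lambda^*=1$. Since there is no bounded solution at $\lambda=1$, the extremal solution is unbounded. ∎
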